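\documentclass[12pt,leqno]{article}

\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Zg}{\mathcal{Z}(\mathfrak{g})}
\newcommand{\Ug}{\mathcal{U}(\mathfrak{g})}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Spectral Synthesis on Semisimple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Schwartz proved that every closed translation-invariant space of functions on the line is spanned by exponential polynomials, and Ehrenpreis and Mautner proved an analogue for $PSL(2,\R)$. We determine the connected semisimple Lie groups with finite center for which this analogue is true: they are the groups of real rank at most one. The positive part is a case of a theorem about every homogeneous vector bundle over a homogeneous space on which a compact subgroup has an orbit of codimension one. We also solve the corresponding problem for all quotients of these semisimple groups by compact subgroups.
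\end{abstract}

\section{Introduction}

Our aim is to decide when a closed, translation-invariant space of functions on a semisimple Lie group can be recovered from the Harish-Chandra modules that it contains. This is the problem of \emph{spectral synthesis}. No growth condition is imposed on the functions, so they have no Fourier transforms, and all representations must be taken into account, unitary or not.

The subject began with the theorem of Schwartz \cite{Schwartz} that every closed translation-invariant subspace of $C^\infty(\R)$ is the closed span of the functions $t^ne^{zt}$ in it. Gurevich \cite{Gurevich} showed that on $\R^2$ such a subspace can be nonzero and yet contain no exponential at all.

On a semisimple group $G$ one considers subspaces invariant under left and right translations, and the exponential polynomials are replaced by matrix coefficients of Harish-Chandra modules. Ehrenpreis and Mautner \cite{EM} proved the analogue of Schwartz's theorem for $PSL(2,\R)$ in 1959. Rashevskii \cite{Rashevskii} treated $SL(2,\C)$, and Weit \cite{Weit} treated the motion group of the plane. For a general group of real rank one there are theorems about functions fixed by a maximal compact subgroup $K$: see Bagchi and Sitaram \cite{BS} for $K\backslash G/K$, and Wawrzy\'nczyk \cite{Wawrzynczyk} and Platonov \cite{Platonov} for $G/K$. Berenstein and Gay \cite{BG} carried Gurevich's phenomenon over to symmetric spaces of higher rank. To our knowledge the problem on the group itself has remained open for general groups of real rank one.

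Let $G$ be connected, noncompact and semisimple with finite center, and let $\g=\mathfrak k\oplus\mathfrak p$ be a Cartan decomposition. We shall prove three things.

The first is the solution of the problem on the group:
\[
\text{\emph{two-sided synthesis holds on $G$}}
\quad\Longleftrightarrow\quad
\text{\emph{$G$ has real rank one.}}
\]
In higher rank there is even a nonzero closed two-sided invariant subspace that contains no nonzero matrix coefficient.

The second is the general theorem behind the positive answer. Synthesis holds for the sections of every homogeneous vector bundle over a homogeneous space of a connected Lie group, provided that some compact subgroup has an orbit of codimension at most one. See Paragraph~\ref{par-main}. This covers all homogeneous bundles over the Riemannian symmetric spaces of rank one, and also the pseudo-Riemannian hyperboloids of every signature.

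The third is that for compact isotropy groups this condition cannot be weakened. If $H$ is a closed subgroup of $K$, then synthesis holds on $G/H$ if and only if $H$ is transitive on the unit sphere of $\mathfrak p$. In particular, one-sided synthesis on $G$ always fails.

The classical approach goes through a Paley--Wiener theorem, and so it has to keep track of the parameters at which the principal series becomes reducible. We shall avoid this. We solve a wave equation and record finitely many derivatives of the solution at one or two points, as functions of time. An energy estimate shows that this embeds each isotypical space as a \emph{closed} subspace of $C^\infty(\R,\C^m)$. Reducibility affects the image, but Schwartz's theorem applies to all closed invariant subspaces, so the image never has to be described. The use of hyperbolic equations to transfer problems to the line is the transmutation method of Delsarte and Lions; see \cite{Lions}, and \cite{Trimeche} for its use in the theory of scalar mean-periodic functions.

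Section~\ref{sec-defs} contains the definitions and the facts we need about the line. The general theorem is proved in Section~\ref{sec-positive}. In Section~\ref{sec-class} we specialize to semisimple groups, construct the counterexamples, and state the resulting classification. We do not settle the converse for pseudo-Riemannian symmetric spaces of higher split rank, other than the groups themselves.

\section{Invariant subspaces}\label{sec-defs}

Here we shall formulate the problem on a general homogeneous space, and then discuss the line. Functions are complex-valued, vector bundles are complex and of finite rank, and spaces of smooth sections carry their usual Fr\'echet topology. We write $\Ug$ for the complex enveloping algebra of a real Lie algebra $\g$, and $\Zg$ for its center.

\subsection{Spectral synthesis}\label{par-defs}

Let $G$ be a connected Lie group and $K$ a compact connected subgroup. Let $Y$ be a homogeneous space for $G$, and let $E$ be a $G$-equivariant vector bundle over $Y$. Denote by $\pi$ the action of $G$, and also of $\Ug$, on $C^\infty(Y,E)$. A closed $G$-invariant subspace is invariant under $\Ug$.

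\begin{defn}
A smooth section is \emph{finite} if it is $K$-finite and $\Zg$-finite. We say that \emph{synthesis holds} in $C^\infty(Y,E)$ if every closed $G$-invariant subspace is the closure of the set of finite sections that it contains.
\end{defn}

\begin{remark}
One can ask the same question about continuous sections, or about distributional sections with the weak topology. Convolution with an approximate identity on $G$ shows that $V\mapsto V\cap C^\infty(Y,E)$ is a bijection from the closed invariant subspaces of either space to those of $C^\infty(Y,E)$, whose inverse is the operation of closure. So nothing is lost by working with smooth sections.
\end{remark}

\begin{example}
Let $G$ be semisimple with finite center, let $K$ be a maximal compact subgroup, and regard $G$ as a homogeneous space for $G\times G$, with compact subgroup $K\times K$. In this case we speak of \emph{two-sided} synthesis. The finite functions are the matrix coefficients of Harish-Chandra modules. They are real-analytic, and each generates a module of finite length; see \cite{Wallach} for these standard facts.

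A closed two-sided invariant subspace that contains a nonzero finite function contains all the $K$-finite matrix coefficients of some irreducible admissible representation. Indeed it contains an irreducible Harish-Chandra module for $G\times G$, which is a tensor product of two irreducible modules for $G$. Evaluation at the identity is an invariant pairing between the factors, and it is nonzero by analyticity. So the factors are dual to one another, and a comparison of Taylor series identifies the functions in the module with matrix coefficients.
\end{example}

\subsection{The line}\label{par-line}

We shall use the following part of Schwartz's theorem.

\begin{theorem}[\cite{Schwartz}]
Every nonzero closed translation-invariant subspace of $C^\infty(\R)$ contains a function $e^{zt}$ with $z\in\C$.
\end{theorem}

We need a vector-valued version. It is known (compare \cite{KT}), but the deduction is short and we include it.

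\begin{lemma}
If $M\subseteq C^\infty(\R,\C^m)$ is a closed translation-invariant subspace, then the exponential polynomials in $M$ are dense in $M$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the convolution algebra of compactly supported distributions on $\R$. Identify $\mu\in\mathcal A$ with the entire function $z\mapsto\mu(e^{zt})$. Then $\mathcal A$ is an integral domain containing $\C[z]$, and an element that vanishes at $z_0$ is divisible in $\mathcal A$ by $z-z_0$. The annihilator $M^\perp$ is a submodule of $\mathcal A^m$. Suppose that $\phi\in\mathcal A^m$ annihilates the exponential polynomials in $M$. By the Hahn--Banach theorem it suffices to show that $\phi\in M^\perp$.

The quotient $\mathcal A^m/(z-z_0)^n\mathcal A^m$ is dual to the finite-dimensional space of functions $p(t)e^{z_0t}$, where $p$ is a $\C^m$-valued polynomial of degree less than $n$. Those among them that are annihilated by $M^\perp$ lie in $M$, and so are annihilated by $\phi$. Therefore
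\begin{equation}\label{eq-local}
\phi\in M^\perp+(z-z_0)^n\mathcal A^m\qquad\text{for all $z_0\in\C$ and $n\ge0$.}
\end{equation}

Choose a maximal $\mathcal A$-linearly independent set $\mu_1,\dots,\mu_k$ in $M^\perp$, and let $\delta$ be a nonzero $k\times k$ minor of the matrix that they form (put $\delta=1$ if $k=0$). Let $\mathcal S$ be the set of elements of $\mathcal A^m$ in their span over the fraction field of $\mathcal A$. Then $M^\perp\subseteq\mathcal S$, and $\delta\mathcal S\subseteq M^\perp$ by Cramer's rule. By \eqref{eq-local}, the minors of size $k+1$ of $(\mu_1,\dots,\mu_k,\phi)$ vanish to infinite order. So they are zero, and $\phi\in\mathcal S$.

Given $z_0$, write $\delta=(z-z_0)^n\delta_1$ with $\delta_1(z_0)\neq0$, and write $\phi=\mu+(z-z_0)^n\psi$ as in \eqref{eq-local}. Then $\psi\in\mathcal S$, and so
\[
\delta_1\phi=\delta_1\mu+\delta\psi\in M^\perp .
\]
This says that $\delta_1$ annihilates the scalar functions
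\[
s\longmapsto\phi\bigl(h(\,\cdot+s)\bigr)\qquad(h\in M).
\]
These form a translation-invariant space, and its closure cannot contain $e^{z_0s}$. Since $z_0$ is arbitrary, the space is zero by Schwartz's theorem. Hence $\phi\in M^\perp$.
\end{proof}

\begin{corollary}
Let $M\subseteq C^\infty(\R,\C^m)$ be a closed subspace that consists of even functions and is invariant under the operators
\[
h(t)\longmapsto\tfrac12\bigl(h(t+s)+h(t-s)\bigr)\qquad(s\in\R).
\]
Then the exponential polynomials in $M$ are dense in $M$.
\end{corollary}

\begin{proof}
For even $h$, the displayed function is the even part of a translate of $h$. So taking even parts is a continuous projection onto $M$ from the closed span of all translates of $M$. It preserves exponential polynomials, and the lemma applies to that closed span.
\end{proof}

\section{Spaces of cohomogeneity one}\label{sec-positive}

We keep the notation $G$, $K$, $Y$, $E$ of Paragraph~\ref{par-defs}. Our goal in this section is to prove synthesis when $K$ has an orbit of codimension one. The argument has three ingredients: a wave equation that preserves all closed invariant subspaces, the radial form of that equation, and an estimate for the radial equation.

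\subsection{The wave equation}\label{par-wave}

Fix an $\operatorname{Ad}(K)$-invariant inner product on $\g$, with orthonormal basis $\{Z_i\}$, and put
\[
L=\sum_i\pi(Z_i)^2 .
\]
This operator commutes with $K$ and with $\Zg$. Its principal symbol is scalar, and since $G$ is transitive it defines a $K$-invariant Riemannian metric on $Y$. An orbit map $G\to Y$ is a Riemannian submersion for the right-invariant metric on $G$. So $Y$ is complete.

We recall a standard fact. Let $L$ be any second order operator on a vector bundle over a complete Riemannian manifold that has the same principal part as the connection Laplacian $\operatorname{tr}\nabla^2$. Then for every smooth section $f$ the Cauchy problem
\[
u_{tt}=Lu,\qquad u|_{t=0}=f,\qquad u_t|_{t=0}=0
\]
has a unique smooth solution, which depends continuously on $f$. See \cite[Section 3.2]{BGP}; data with noncompact support are handled by a partition of unity and finite propagation speed.

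Write $u(\,\cdot\,,t)=C(t)f$. By uniqueness, $C(t)$ commutes with $K$ and $L$, and
\begin{equation}\label{eq-cos}
C(-t)=C(t),\qquad C(t)C(s)=\tfrac12\bigl(C(t+s)+C(t-s)\bigr).
\end{equation}

\begin{lemma}
Every closed $G$-invariant subspace $V\subseteq C^\infty(Y,E)$ is invariant under $C(t)$.
\end{lemma}

\begin{proof}
Let $f\in V$, and let $\ell$ be a continuous linear functional that vanishes on $V$. The function
\[
\varphi(g,t)=\ell\bigl(\pi(g)C(t)f\bigr)
\]
is smooth on $G\times\R$. It satisfies $\varphi_{tt}=\sum Z_i^2\varphi$, where the $Z_i$ act as left-invariant vector fields, and its Cauchy data are zero. The left-invariant metric on $G$ is complete, so $\varphi=0$ by uniqueness. In particular $\ell(C(t)f)=0$.
\end{proof}

\subsection{Reduction to one variable}

In Paragraphs~\ref{par-geod} and \ref{par-radial} we assume that $K$ has an orbit of codimension one.

\subsubsection{Normal geodesics}\label{par-geod}

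The geometry that we need is classical, but we shall give the arguments. Let $n=\dim Y$, and let $\gamma\colon\R\to Y$ be a unit-speed geodesic that is normal at $\gamma(0)$ to an orbit of codimension one. Every point is joined to this orbit by a shortest geodesic, which is normal to it. So every compact subset of $Y$ lies in $K\cdot\gamma([-R,R])$ for some $R$.

Regard the elements $X\in\mathfrak k$ as Killing fields on $Y$. Along $\gamma$ they are Jacobi fields. They are everywhere orthogonal to $\dot\gamma$, because $\langle X,\dot\gamma\rangle$ is constant. Moreover
\begin{equation}\label{eq-lagr}
\langle\nabla_{\dot\gamma}X,X'\rangle-\langle\nabla_{\dot\gamma}X',X\rangle=\langle[X,X'],\dot\gamma\rangle=0\qquad(X,X'\in\mathfrak k).
\end{equation}

Fix an $(n{-}1)$-dimensional subspace of $\mathfrak k$ whose values at $\gamma(0)$ span $\dot\gamma(0)^\perp$. Given $r_0\in\R$, choose a basis $X_1,\dots,X_{n-1}$ of this subspace so that the first $l$ fields vanish at $\gamma(r_0)$ and the others are linearly independent there. At $r_0$ the vectors $\nabla_{\dot\gamma}X_i$ with $i\le l$ are linearly independent, since a Jacobi field is determined by its value and derivative. By \eqref{eq-lagr} they are normal to the orbit. Hence the fields
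\begin{equation}\label{eq-frame}
e_i=(r-r_0)^{-\epsilon_i}X_i,\qquad
\epsilon_i=\begin{cases}1&i\le l\\0&i>l,\end{cases}
\end{equation}
form a smooth frame for $\dot\gamma^\perp$ near $r_0$. Call $r_0$ \emph{singular} if $l>0$. By \eqref{eq-frame} the singular values form a closed discrete set.

At a singular value the normal space to the orbit is spanned by $\dot\gamma$ and the $l$ vectors $\nabla_{\dot\gamma}X_i$. So the orbit of $\dot\gamma(r_0)$ under the isotropy group in $K$ is open in the unit normal sphere. It is also compact, and so it is the whole sphere. In particular it contains $-\dot\gamma(r_0)$, and
\begin{equation}\label{eq-reflect}
K\cdot\gamma(r_0+r)=K\cdot\gamma(r_0-r)\qquad\text{for all $r$.}
\end{equation}

We now define one or two \emph{rays}, each parametrized by an interval $[0,b)$.
\begin{enumerate}[\rm (a)]
\item If there are no singular values, take $\gamma(r)$ and $\gamma(-r)$, with $b=\infty$.
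\item If $r_0$ is the only singular value, take $\gamma(r_0+r)$, with $b=\infty$.
\item Otherwise choose consecutive singular values $r_0<r_1$, and take $\gamma(r_0+r)$ and $\gamma(r_1-r)$, with $b=r_1-r_0$.
\end{enumerate}
A ray has no singular values in $(0,b)$. By \eqref{eq-reflect}, for every compact $Q\subseteq Y$ there is some $b'<b$ such that each $K$-orbit through $Q$ meets one of the rays at a parameter in $[0,b']$.

\subsubsection{The radial equation}\label{par-radial}

For an irreducible representation $\tau$ of $K$, put
\[
\mathcal E_\tau=\bigl[\,C^\infty(Y,E)\otimes\tau^*\,\bigr]^K .
\]
This is the space of $K$-invariant sections of $E\otimes\tau^*$. The operators $L$ and $C(t)$ and the algebra $\Zg$ act on it through the first factor. Fix one of the rays and trivialize $E\otimes\tau^*$ along it, so that each $f\in\mathcal E_\tau$ restricts to a smooth function $F\colon[0,b)\to\C^d$.

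\begin{lemma}
There are smooth matrix-valued functions $A$ and $B$ on $[0,b)$ such that, for every $f\in\mathcal E_\tau$, the restriction of $Lf$ to the ray is
\[
F''+r^{-1}AF'+r^{-2}BF\qquad(0<r<b).
\]
\end{lemma}

\begin{proof}
It suffices to construct $A$ and $B$ locally, and then use a partition of unity in $r$. We work near $r=0$, with the frame \eqref{eq-frame}. Elsewhere the argument is the same, with every $\epsilon_i$ equal to zero.

Choose a connection on $E\otimes\tau^*$. The $K$-invariance of $f$ gives $\nabla_{X_i}f=a_if$, where the $a_i$ are smooth bundle endomorphisms that do not depend on $f$. So along the ray every component of $\nabla f$ is a combination of $F'$ and $r^{-1}F$ with smooth coefficients. Next,
\[
\nabla^2f(e_i,e_j)=r^{-\epsilon_i-\epsilon_j}\bigl(\nabla_{X_i}a_j+a_ja_i\bigr)f-r^{-\epsilon_j}\nabla_{\nabla_{e_i}X_j}f,
\]
which is a combination of $r^{-1}F'$ and $r^{-2}F$ with smooth coefficients. Finally $\nabla^2f(\dot\gamma,\dot\gamma)$ is $F''$ plus a smooth combination of $F'$ and $F$. Since $\dot\gamma$ is a unit vector orthogonal to the $e_i$, and since $L-\operatorname{tr}\nabla^2$ has order at most one, the lemma follows.
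\end{proof}

\subsection{An estimate}\label{par-estimate}

In one space dimension the roles of space and time in the wave equation can be exchanged, and a solution can be estimated from its behavior on a line $r=\text{constant}$. We shall need this when the line is the singular line $r=0$. The price of the singularity is that more derivatives must be recorded.

\begin{lemma}
Let $A$ and $B$ be smooth matrix-valued functions on $[0,b)$. There is an integer $N$ with the following property. For every $b'<b$ there is a constant $C$ such that every smooth function $u\colon[0,b)\times\R\to\C^d$ with
\[
u_{tt}=u_{rr}+r^{-1}Au_r+r^{-2}Bu\qquad(r>0)
\]
satisfies $\sup_{0\le r\le b'}|u(r,0)|\le C\eta$, where
\[
\eta=\max\bigl\{\,|\partial_t^i\partial_r^ju(0,t)| : i\le2,\ j<N,\ |t|\le b'+1\,\bigr\}.
\]
\end{lemma}

\begin{proof}
Put $c(r)=2+2\|A(r)\|+\|B(r)\|$ and $c_0=c(0)$. Choose $N$ so that $2N-2>c_0$. Given $b'$, choose $c_1\ge0$ with $c(r)\le c_0+c_1r$ on $[0,b']$, and put $T=b'+1$. We work in the region $0\le r\le b'$, $|t|\le T$, and we write $C$ for constants that do not depend on $u$.

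Write $u=p+v$, where $p$ is the Taylor polynomial of $u$ in $r$ at $r=0$, of degree less than $N$. Then $v$ is $r^N$ times a smooth function. Put
\[
\Box=\partial_r^2+r^{-1}A\partial_r+r^{-2}B-\partial_t^2,\qquad g=\Box v=-\Box p .
\]
The first expression for $g$ shows that $r^2g$ is smooth and vanishes to order $N$ at $r=0$. The second shows that $|\partial_r^N(r^2g)|\le C\eta$. By Taylor's formula,
\[
|g|\le C\eta\,r^{N-2}.
\]

Now introduce
\[
\varepsilon=|v_r|^2+|v_t|^2+r^{-2}|v|^2,\qquad e(r)=\int_{|t|\le T-r}\varepsilon(r,t)\,dt .
\]
Substitute $v_{rr}=v_{tt}+g-r^{-1}Av_r-r^{-2}Bv$ into $\partial_r\varepsilon$, and use the inequalities
\[
2r^{-2}|v||v_r|\le r^{-1}\varepsilon\quad\text{and}\quad 2|v_r||g|\le r^{-1}\varepsilon+r|g|^2 .
\]
The result is
\[
\partial_r\varepsilon\le\partial_t\bigl(2\re\langle v_r,v_t\rangle\bigr)+r^{-1}c(r)\varepsilon+r|g|^2 .
\]
When we integrate in $t$, the boundary terms from the first summand are absorbed by those from the shrinking of the interval, because $|2\re\langle v_r,v_t\rangle|\le\varepsilon$. Hence
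\[
e'(r)\le(c_0r^{-1}+c_1)\,e(r)+C\eta^2r^{2N-3},
\]
and so
\[
\frac{d}{dr}\Bigl(r^{-c_0}\exp(-c_1r)\,e(r)\Bigr)\le C\eta^2r^{2N-3-c_0}.
\]
The right-hand side is integrable at $0$. The function being differentiated tends to zero there, because $e(r)=O(r^{2N-2})$. Therefore $e(r)\le C\eta^2$ on $(0,b']$. Since $T-r\ge1$, we obtain
\[
|v(r,0)|^2\le C\int_{-1}^1\bigl(|v|^2+|v_t|^2\bigr)\,dt\le C\eta^2 .
\]
Also $|p(r,0)|\le C\eta$, and the lemma is proved.
\end{proof}

\subsection{Transfer to the line}\label{par-main}

\begin{lemma}
Suppose that $K$ has an orbit of codimension one. For each $\tau$ there are an integer $m$ and a linear map
\[
\mathcal T\colon\mathcal E_\tau\longrightarrow C^\infty(\R,\C^m)
\]
that is a homeomorphism onto its image, takes values in the even functions, and satisfies
\[
\mathcal TLf=(\mathcal Tf)'',\qquad
(\mathcal TC(s)f)(t)=\tfrac12\bigl(\mathcal Tf(t+s)+\mathcal Tf(t-s)\bigr).
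\]
\end{lemma}

\begin{proof}
Restrict $C(t)f$ to one of the rays. By Paragraph~\ref{par-radial} the resulting function $u(r,t)$ satisfies an equation of the kind studied in Paragraph~\ref{par-estimate}. With $N$ as there, let $\mathcal Tf(t)$ be the list of the vectors $\partial_r^ju(0,t)$, for all $j<N$ and for each ray. This defines a continuous linear map. Evenness and the two identities follow from \eqref{eq-cos} and the wave equation.

Let $Q\subseteq Y$ be compact, and give $E\otimes\tau^*$ a $K$-invariant Hermitian metric. The norm of an element of $\mathcal E_\tau$ is constant on $K$-orbits. So by the last sentence of Paragraph~\ref{par-geod}, the estimate applied to $L^kf$ gives
\[
\sup_Q|L^kf|\le C\,\|\mathcal Tf\|_{C^{2k+2}[-b'-1,\,b'+1]}\qquad(k\ge0).
\]
Since $L$ is elliptic, the seminorms on the left define the topology of $\mathcal E_\tau$. Hence $\mathcal T$ is injective and its inverse is continuous.
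\end{proof}

\begin{theorem}
Let $G$ be a connected Lie group, let $E$ be an equivariant vector bundle over a homogeneous space $Y$ for $G$, and let $K\subseteq G$ be a compact connected subgroup that has an orbit of codimension at most one in $Y$. Then synthesis holds in $C^\infty(Y,E)$.
\end{theorem}

\begin{proof}
Let $V$ be a closed invariant subspace, and put $V_\tau=[V\otimes\tau^*]^K$. By the Peter--Weyl theorem, the components of the elements of the spaces $V_\tau$ span a dense subspace of $V$, and they are $K$-finite. So it suffices to show that the $\Zg$-finite elements are dense in each $V_\tau$.

If $K$ has an open orbit then it is transitive, so $\mathcal E_\tau$ is finite-dimensional and there is nothing to prove. Otherwise we use the map $\mathcal T$. The space $\mathcal T(V_\tau)$ is complete, and hence closed in $C^\infty(\R,\C^m)$. By Paragraph~\ref{par-wave}, $V_\tau$ is invariant under the operators $C(s)$. So the corollary in Paragraph~\ref{par-line} applies to $\mathcal T(V_\tau)$. It shows that the elements $f\in V_\tau$ for which $\mathcal Tf$ is an exponential polynomial are dense in $V_\tau$.

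For such an $f$ there is a nonzero polynomial $q$ with $q(\partial_t^2)\mathcal Tf=0$, and then $q(L)f=0$. The kernel of $q(L)$ in $\mathcal E_\tau$ is finite-dimensional, since $\mathcal T$ embeds it in the kernel of $q(\partial_t^2)$. It is also invariant under $\Zg$. So $f$ is $\Zg$-finite.
\end{proof}

\begin{example}
The hypothesis holds in the following cases, with $K$ a maximal compact subgroup and with any equivariant bundle.
\begin{enumerate}[\rm (a)]
\item The Riemannian symmetric spaces of noncompact type and rank one.
\item The hyperboloids $SO_0(p,q)/SO_0(p{-}1,q)$ with $p,q\ge1$, and more generally the symmetric spaces of split rank one of connected semisimple groups with finite center.
\item The spaces $G/MN$ and $G/N$, where $G$ is such a group of real rank one and $MAN$ is a minimal parabolic subgroup. The Whittaker line bundles over $G/N$ are included.
\item The motion group $SO(n)\ltimes\R^n$, under two-sided translations.
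\end{enumerate}
\end{example}

\section{The classification for semisimple groups}\label{sec-class}

From now on $G$ is a connected, noncompact semisimple Lie group with finite center, $K$ is a maximal compact subgroup, and $\g=\mathfrak k\oplus\mathfrak p$ is the Cartan decomposition. Fix a maximal abelian subspace $\mathfrak a\subseteq\mathfrak p$. Its dimension is the real rank of $G$.

After recording what Section~\ref{sec-positive} gives, we shall exhibit two obstructions to synthesis:
\begin{enumerate}[\rm (a)]
\item If the principal series depends on two or more continuous parameters, then Gurevich's example can be moved to $G$.
\item If there is only one parameter, but the representations occur with infinite multiplicity, then one can impose infinitely many relations that smooth functions can satisfy and analytic eigenfunctions cannot.
\end{enumerate}

\subsection{Real rank one}\label{par-rank-one}

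The double coset $K\exp(X)K$ of a regular element $X\in\mathfrak a$ has codimension $\dim\mathfrak a$ in $G$. So the theorem in Paragraph~\ref{par-main} applies to $G\times G$ and $K\times K$ when the real rank is one.

\begin{theorem}
If $G$ has real rank one, then two-sided synthesis holds on $G$. \qed
\end{theorem}

Here is the dual statement.

\begin{corollary}
If $G$ has real rank one, then every closed two-sided ideal $J$ in the convolution algebra $C_c^\infty(G)$ is an intersection of kernels of admissible representations of finite length. If $J$ is proper, then it is annihilated by an irreducible admissible representation.
\end{corollary}

\begin{proof}
The annihilator $J^\perp$ is a closed two-sided invariant space of distributions. By the theorem and the remark in Paragraph~\ref{par-defs}, $J$ is the annihilator of the finite functions $\varphi\in J^\perp$. Let $\pi_\varphi$ be the representation on the closed span of the right translates of $\varphi$ in $C^\infty(G)$. It is admissible and of finite length. It annihilates $J$, because $J^\perp$ is invariant on both sides. Conversely, $\pi_\varphi(f)=0$ implies that $\int f\varphi=0$. This proves the first assertion. For the second, take an irreducible subquotient of a nonzero $\pi_\varphi$.
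\end{proof}

\subsection{Higher real rank}\label{par-higher}

We shall combine two published results.

\begin{theorem}[\cite{Gurevich}]
There is a nonzero closed translation-invariant subspace of $C^\infty(\R^2)$ that contains no exponential function.
\end{theorem}

For the second, let $\mathfrak m$ be the centralizer of $\mathfrak a$ in $\mathfrak k$, let $\mathfrak t$ be a Cartan subalgebra of $\mathfrak m$, and put $\mathfrak h=\mathfrak a\oplus i\mathfrak t$. The Weyl group $W$ of $\g_\C$ acts on this real vector space. For a compactly supported distribution $\beta$ on a real vector space, write $\widehat\beta(\Lambda)=\beta(e^\Lambda)$, where $\Lambda$ is in the complexified dual. Let $\mathcal H$ be the algebra of $K{\times}K$-finite functions in $C_c^\infty(G)$.

\begin{theorem}[{\cite[Theorem III.4.2]{Arthur}}]
Let $\beta$ be a $W$-invariant, compactly supported distribution on $\mathfrak h$. For every $f\in\mathcal H$ there is a unique $f_\beta\in\mathcal H$ such that
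\[
\pi(f_\beta)=\widehat\beta(\Lambda)\,\pi(f)
\]
for every irreducible admissible representation $\pi$, where $\Lambda\in\mathfrak h_\C^*$ represents the infinitesimal character of $\pi$.
\end{theorem}

The passage from $\mathfrak a$ to $K$-bi-invariant functions in the next proof is in the spirit of \cite{BG}. Arthur's multipliers serve to control all the other $K$-types at the same time.

\begin{lemma}
If $G$ has real rank at least two, then there is a closed two-sided invariant subspace $V\subseteq C^\infty(G)$ that contains a nonzero $K$-bi-invariant function and contains no nonzero finite function.
\end{lemma}

\begin{proof}
Pull back Gurevich's subspace along a linear surjection $\mathfrak a\to\R^2$. We obtain a nonzero closed translation-invariant subspace $V_0\subseteq C^\infty(\mathfrak a)$ without exponentials. Its annihilator $I$ is an ideal of compactly supported distributions whose transforms have no common zero in $\mathfrak a_\C^*$.

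Regard $\mu\in I$ as a distribution on $\mathfrak h$, and let $\beta(\mu)$ be the convolution product of all its $W$-translates. Thus
\[
\widehat{\beta(\mu)}(\Lambda)=\prod_{w\in W}\widehat\mu\bigl((w\Lambda)|_{\mathfrak a}\bigr).
\]
The vector space $I$ is not a finite union of proper subspaces. So for each $\Lambda$ there is some $\mu\in I$ for which this product is nonzero. Let $J$ be the span of the functions $f_{\beta(\mu)}$ with $f\in\mathcal H$ and $\mu\in I$, and let $V$ be the annihilator of $J$ in $C^\infty(G)$.

By the uniqueness in Arthur's theorem, $J$ is a two-sided ideal in $\mathcal H$. Since $\mathcal H$ is dense in $C_c^\infty(G)$, it follows that $V$ is invariant under left and right translations. No irreducible admissible representation annihilates $J$. So $V$ contains no nonzero finite function, by the example in Paragraph~\ref{par-defs}.

It remains to find a bi-invariant function in $V$. Let $\mathsf a\colon G\to\mathfrak a$ be the Iwasawa projection, so that $g\in K\exp(\mathsf a(g))N$, and let $\rho$ be the usual half-sum of positive restricted roots. For $v\in C^\infty(\mathfrak a)$ put
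\[
\mathcal Pv(g)=\int_Ke^{-\rho(\mathsf a(gk))}\,v(\mathsf a(gk))\,dk .
\]
This function is smooth and $K$-bi-invariant, and $\mathcal Pv(e)=v(0)$. The function $\mathcal P(e^\lambda)$ is Harish-Chandra's spherical function. It is a matrix coefficient of an irreducible admissible representation with infinitesimal character $\lambda+\rho_{\mathfrak m}$, where $\rho_{\mathfrak m}$ is the half-sum of the positive roots of $\mathfrak m$.

For $f\in\mathcal H$, define a compactly supported distribution $\alpha_f$ on $\mathfrak a$ by $\alpha_f(v)=\int_Gf\cdot\mathcal Pv$. With $\beta=\beta(\mu)$ we have
\[
\widehat{\alpha_{f_\beta}}(\lambda)=\widehat\beta(\lambda+\rho_{\mathfrak m})\,\widehat{\alpha_f}(\lambda)=\widehat\mu(\lambda)\,\widehat\nu(\lambda)\,\widehat{\alpha_f}(\lambda).
\]
Here $\nu$ is obtained by convolving the translates $w\mu$ with $w\ne1$, multiplying by $e^{\rho_{\mathfrak m}}$, and pushing forward along the projection $\mathfrak h\to\mathfrak a$. Hence $\alpha_{f_\beta}=\mu*\nu*\alpha_f$ belongs to $I$. This shows that $\mathcal P(V_0)\subseteq V$. To finish, choose $v\in V_0$ with $v(0)\ne0$.
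\end{proof}

\subsection{Compact isotropy groups}\label{par-compact}

In this paragraph $G$ has real rank one, and $H$ is a closed subgroup of $K$ that is \emph{not} transitive on the unit sphere of $\mathfrak p$. We shall show that synthesis fails in $C^\infty(G/H)$. Write $R$ for the right regular action on $C^\infty(G)$, and $P$ for the average of $R$ over $K$. Let $\Omega$ be the Casimir operator. Recall that $\Omega$ generates the algebra of invariant differential operators on $G/K$; for this and for the properties of spherical functions used below, see \cite{Helgason}.

\subsubsection{Spherical means}

Fix a unit vector $X\in\mathfrak a$, and put
\[
M_rf(g)=\int_K(Pf)(gk\exp rX)\,dk .
\]
Let $\varphi_z(r)$ be the value at $\exp rX$ of the spherical function with Casimir eigenvalue $z$. If $\Omega Pf=zPf$, then $M_rf=\varphi_z(r)Pf$. The function $\varphi_z$ is a nonzero solution of a second order differential equation that is regular for $r>0$. So $\varphi_z$ and $\varphi_z'$ have no common zero there. By continuity in $z$, the numbers
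\[
\kappa_j=\min_{|z|\le j}\,\max\bigl\{|\varphi_z(j)|,|\varphi_z'(j)|\bigr\}\qquad(j=2,3,\dots)
\]
are positive. We shall use indices $m=(j,i)$ with $j\ge2$ and $i\in\{0,1\}$, and we put
\[
N_m=\partial_r^iM_r\big|_{r=j}.
\]

\subsubsection{Differential operators}

The unit sphere of $\mathfrak p$ is connected and $H$ is not transitive on it. So the $H$-invariant polynomials on $\mathfrak p$ restrict to an infinite-dimensional space of functions on the sphere. Each $K$-type has finite multiplicity on the sphere, since $K$ is transitive on it. We can therefore choose nonzero, homogeneous, $H$-invariant elements $p_m\in S(\mathfrak p_\C)$, one for each index $m$, that lie in distinct nontrivial $K$-isotypical components.

Let $u_m$ and $v_m$ be the images in $\Ug$ of $p_m$ and $\overline{p_m}$ under symmetrization. If $y$ is a right $K$-invariant function, then $PR(u)y=R(u^\natural)y$, where $u^\natural$ is the average of $u\in\Ug$ over $\operatorname{Ad}(K)$. By Schur orthogonality,
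\begin{equation}\label{eq-orth}
PR(u_m)y=PR(v_m)y=0,\qquad
PR(v_m)R(u_n)y=\begin{cases}Q_m(\Omega)y&n=m\\0&n\ne m,\end{cases}
\end{equation}
for some polynomials $Q_m$. Each $Q_m$ is nonzero, because the principal symbol of $Q_m(\Omega)$ at the base point is the $K$-average of $|p_m|^2$.

We shall also need a bound for analytic functions. The number $R(v_m)f(k)$ is obtained by applying $\overline{p_m}(\partial)$ at the origin to the function $\xi\mapsto f(k\exp\xi)$ on $\mathfrak p$. Let $d_j$ be the larger of the degrees of $p_{(j,0)}$ and $p_{(j,1)}$. By Cauchy's inequalities and the compactness of $K$, there are constants $b_j>0$ with the following property: for every real-analytic $f$ on $G$ there is some $C_f\ge1$ such that
\begin{equation}\label{eq-cauchy}
|PR(v_m)f(e)|\le b_j\,C_f^{\,d_j+1}\qquad\text{for all $m=(j,i)$.}
\end{equation}

\subsubsection{A subspace without synthesis}

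Put $c_j=b_j\,j^{d_j+2}/\kappa_j$, and define
\[
V=\bigl\{\,f\in C^\infty(G/H) : PR(v_m)f=c_jN_mf\ \text{ for all $m=(j,i)$}\,\bigr\}.
\]
All the operators involved are continuous and commute with left translations. So $V$ is a closed invariant subspace.

\begin{lemma}
The operator $P$ vanishes on the finite functions in $V$, but it does not vanish on $V$. Hence synthesis fails in $C^\infty(G/H)$.
\end{lemma}

\begin{proof}
Suppose that $f\in V$ is finite and that $Pf\ne0$. By elliptic regularity $f$ is real-analytic. Apply a suitable polynomial in $\Omega$, then translate on the left and rescale. We obtain a real-analytic function in $V$, still to be called $f$, with
\[
\Omega Pf=zPf\quad\text{and}\quad Pf(e)=1
\]
for some $z\in\C$. Choose $j\ge\max\{2,|z|,C_f\}$. For one of the two indices $m=(j,i)$ we have $|N_mf(e)|\ge\kappa_j$. The definition of $V$ then gives
\[
|PR(v_m)f(e)|\ge c_j\kappa_j=b_j\,j^{d_j+2},
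\]
which contradicts \eqref{eq-cauchy}.

For the second assertion, regard $K$-bi-invariant functions as radial functions on $G/K$, with $r$ the distance from the base point. Let $w$ be a nonzero smooth radial function supported in $r\le1$. Then $N_mw$ is radial and vanishes for $r<j-1$. For radial $y_m$ the equation
\[
Q_m(\Omega)y_m=c_jN_mw
\]
is a linear ordinary differential equation without singular points in $r>0$. It has a solution that vanishes for $r<j-1$, and this solution is a smooth function on $G$. The sum
\[
f=w+\sum_mR(u_m)y_m
\]
is locally finite. It is right $H$-invariant, because the $u_m$ are $H$-invariant. By \eqref{eq-orth} we have $Pf=w$, and
\[
PR(v_m)f=Q_m(\Omega)y_m=c_jN_mw=c_jN_mf .
\]
So $f\in V$ and $Pf\ne0$.
\end{proof}

\subsection{Statement of the classification}

For compact groups synthesis is a consequence of the Peter--Weyl theorem. For the remaining groups the preceding paragraphs give the following answer.

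\begin{theorem}
Let $G$ be a connected, noncompact semisimple Lie group with finite center.
\begin{enumerate}[\rm (i)]
\item If $G$ has real rank one, then every closed two-sided invariant subspace of $C^\infty(G)$ is the closure of the set of matrix coefficients of Harish-Chandra modules that it contains.
\item If $G$ has real rank at least two, then some nonzero closed two-sided invariant subspace of $C^\infty(G)$ contains no nonzero matrix coefficient of a Harish-Chandra module.
\item If $H$ is a closed subgroup of $K$, then synthesis holds in $C^\infty(G/H)$ if and only if $H$ is transitive on the unit sphere of $\mathfrak p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (i) and (ii) were proved in Paragraphs~\ref{par-rank-one} and \ref{par-higher}.

The orbits of $K$ on $G/H$ correspond, with the same codimensions, to the orbits of $H$ on $K\backslash G\cong\mathfrak p$. So if $H$ is transitive on the sphere, then the theorem in Paragraph~\ref{par-main} applies.

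Suppose that $H$ is not transitive on the sphere. If the real rank is one, then synthesis fails by Paragraph~\ref{par-compact}. If the real rank is larger, let $V$ be the subspace from Paragraph~\ref{par-higher}. Then $V\cap C^\infty(G/H)$ is nonzero, closed and left-invariant. Let $f$ be a function in it that is left $K$-finite and $\Zg$-finite. The right $K$-isotypical components of $f$ lie in $V$ and are finite for $G\times G$, so they all vanish. Hence $f=0$, and synthesis fails in this case too.
\end{proof}

\end{document}
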